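\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\ave}{\mathbb{E}}
\newcommand{\ee}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cy}{\mathcal{Y}}
\newcommand{\cz}{\mathcal{Z}}
\newcommand{\bo}{\boldsymbol{\omega}}
\newcommand{\dens}{\mathrm{dens}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\meg}{\geqslant}
\newcommand{\mik}{\leqslant}

\begin{document}

\title{Measurable events indexed by Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
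A finite subset of a Euclidean space is called transitive if its symmetries act transitively on it. Let $X$ be a subset of a finite transitive set and let $\ee>0$. We prove that there is a finite Euclidean set $Y$ such that every subset of $Y$ with at least $\ee|Y|$ elements contains a congruent copy of $X$. Consequently, if events of probability at least $\ee$ are indexed in an arbitrary way by a Euclidean space of large dimension, then the events indexed by some copy of $X$ are highly correlated.

This is the density version of K\v{r}\'{\i}\v{z}'s theorem and of its recent extension to all transitive sets. Frankl and R\"odl proved it for simplices. To our knowledge it is new already for the regular pentagon.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Suppose that a structure has a Ramsey property, and attach to each of its points an event of probability at least $\ee$. Must the events attached to some substructure occur together, with probability bounded away from zero? This problem is formulated by P. Dodos, V. Kanellopoulos and K. Tyros in \cite[\S 1.1]{DKT}, where it is solved for level products of homogeneous trees. For words over a finite alphabet, the positive answer is equivalent to the density Hales--Jewett Theorem of H. Furstenberg and Y. Katznelson \cite{FK}.

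The answer is not a formal consequence of the corresponding coloring theorem. For example, if $\xi_0,\xi_1,\dots$ are independent fair bits, then the events $A_{ij}=\{\xi_i=0,\ \xi_j=1\}$, $i<j$, have probability $1/4$, and $A_{ij}\cap A_{jk}$ is always empty. Yet every finite coloring of the pairs gives the same color to $\{i,j\}$ and $\{j,k\}$ for some $i<j<k$.

We study the problem when the structure is Euclidean space. A \textit{copy} of a finite set $X\subseteq\rr^d$ will always mean an isometric copy. The set $X$ is \textit{Ramsey} \cite{E} if for every $r$ there is $n$ such that every $r$-coloring of $\rr^n$ has a monochromatic copy of $X$. It is \textit{transitive} if its group of distance-preserving permutations acts transitively, and \textit{subtransitive} if it has a copy inside a finite transitive set.

I. K\v{r}\'{\i}\v{z} \cite{K} proved that a set with a solvable transitive group of symmetries is Ramsey. I. Leader, P. A. Russell and M. Walters \cite{LRW} conjectured that the Ramsey sets are exactly the subtransitive ones. The recent classification \cite{O} shows that all subtransitive sets are Ramsey, and that some other sets are Ramsey as well. Much less is known about the following stronger property.

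\begin{defn}
A finite set $X\subseteq\rr^d$ is \emph{density Ramsey} if for every $0<\ee\mik1$ there is a nonempty finite subset $Y$ of a Euclidean space such that every $A\subseteq Y$ with $|A|\meg\ee|Y|$ contains a copy of $X$.
\end{defn}

P. Frankl and V. R\"odl \cite{FR} proved that simplices are density Ramsey, and their results also cover products of simplices, such as boxes. V. R\"odl and M. Sales \cite{RS} showed that, even for simplices, a host set may force monochromatic copies for every number of colors and still have no density property. We know of no earlier density result for the regular pentagon, the first example for which K\v{r}\'{\i}\v{z}'s theorem was needed.

\subsection{The main results}

\subsubsection{Dense subsets of finite sets}

Our main result is the following.

\begin{thm}\label{main}
Every subtransitive set is density Ramsey.
\end{thm}

In particular, the vertex sets of all regular polygons and of all regular polytopes are density Ramsey.

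Theorem \ref{main} differs in nature from the density theorems for Lebesgue measurable sets, such as those of J. Bourgain \cite{B} and of N. Lyall and \'A. Magyar \cite{LM}. These rely on averaging over all rotations, and they say nothing about arbitrary colorings. A density Ramsey set, on the other hand, is Ramsey. Thus the property fails for some spherical sets, for instance the cyclic heptagon of D. P\'alv\"olgyi \cite{P}.

\subsubsection{Measurable events}

The probabilistic form of the result reads as follows. No regularity of the map $x\mapsto A_x$ is assumed.

\begin{thm}\label{events}
For every subtransitive set $X$ and every $0<\ee\mik1$ there exist an integer $n$ and a constant $\theta>0$ with the following property. If $\{A_x:x\in\rr^n\}$ are events in a probability space with $\mu(A_x)\meg\ee$ for all $x$, then there is a copy $X'\subseteq\rr^n$ of $X$ such that
\begin{equation}
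\mu\Big(\bigcap_{x\in X'}A_x\Big)\meg\theta.
\end{equation}
\end{thm}

To deduce it, let $Y\subseteq\rr^n$ be given by Theorem \ref{main} for $\ee/2$. With probability at least $\ee/2$, at least $(\ee/2)|Y|$ of the events $\{A_y:y\in Y\}$ occur. So we may take $\theta=\ee\,2^{-|Y|-1}$.

\subsection{Consequences and limitations}

Theorem \ref{main} applies to every translation-invariant notion of density.

\begin{cor}
Let $X$ be subtransitive, let $\ee>0$ and let $n$ be large enough. If $m$ is a translation-invariant finitely additive probability measure on the subsets of $\rr^n$, then every set $A$ with $m(A)\meg\ee$ contains a copy of $X$.
\end{cor}

Indeed, take $Y\subseteq\rr^n$ as in Theorem \ref{main}. Some point $t$ belongs to at least $\ee|Y|$ of the sets $A-y$, $y\in Y$, and then $A\cap(Y+t)$ contains a copy of $X$.

Two questions are not settled here. Our proof is infinitary and gives no estimate for $n$ or $\theta$. Also, we do not know whether the Ramsey sets of \cite{O} which are not subtransitive are density Ramsey.

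\subsection{Organization of the paper}

Notation and the dynamical setting are in \S2. In \S3 we prove the coloring theorem that we need, and in \S4 two tiling lemmas; these two sections are purely combinatorial. In \S5 we outline the argument and state its three main steps, which are proved in \S6. The proof of Theorem \ref{main} is assembled in \S7.

\section{Background material}

We write $[n]=\{1,\dots,n\}$. Finite sets carry the uniform probability measure; we denote it by $\dens$, and averages by $\ave$. Functions on probability spaces are real-valued unless stated otherwise, and $\|\cdot\|$ is the $L^2$ norm.

\subsection{Lines}

Let $G$ be a finite group. For $w\in G^N$, a nonempty set $I\subseteq[N]$ and $g\in G$, let $wg^I$ be obtained from $w$ by replacing $w_i$ with $w_ig$ for every $i\in I$. The set $\{wg^I:g\in G\}$ is a \textit{line}. The coordinates in $I$ are \textit{active}, and $|I|$ is the \textit{degree} of the line. The following fact is immediate.

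\begin{fact}\label{copy}
Let $G$ act transitively by isometries on $Y\subseteq\rr^d$, let $y_0\in Y$ and let $t_1,\dots,t_N>0$. The map $w\mapsto(\sqrt{t_i}\,w_iy_0)_{i=1}^N$ sends every line with $\sum_{i\in I}t_i=1$ onto a copy of $Y$.
\end{fact}

\subsection{Step functions}

It suffices to prove Theorem \ref{main} for transitive sets. We fix a transitive set $X$ with at least two points. Let $\kk$ be the countable field of all complex numbers which are algebraic over the field generated by the coordinates of the points of $X$. Let $\cc$ be the class of all transitive sets, in any dimension, with at least two points and with coordinates in $\kk\cap\rr$.

Every element of $\kk$ is a finite sum of elements of $\kk$ of modulus one. Indeed, it suffices to consider $0<|z|\mik2$, and then $z$ is the sum of the two numbers $z/2\pm i(z/|z|)\sqrt{1-|z|^2/4}$.

An \textit{elementary set} is a finite union of intervals $[a,b)\subseteq[0,\infty)$ with rational endpoints. Let $\Gamma$ be the additive group of finite $\kk$-linear combinations of indicators of elementary sets, with the metric of $L^2[0,\infty)$. It is countable, and each of its finite subsets embeds isometrically in a Euclidean space.

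Let $\Sigma$ be the group of isometries of $\Gamma$ of the form $\sigma v=z\cdot(v\circ\pi)$, where for some $m$:
\begin{enumerate}
\item[(a)] $\pi$ permutes finitely many of the intervals $[i/m,(i+1)/m)$ by translations, and is the identity elsewhere;
\item[(b)] $z$ is equal to a constant of modulus one in $\kk$ on each of finitely many of these intervals, and is equal to $1$ elsewhere.
\end{enumerate}
We say that $\sigma$ is \textit{trivial on $J$} if $\pi$ is the identity and $z=1$ on $J$. Every finitely generated subgroup of $\Sigma$ has an abelian subgroup of finite index, so $\Sigma$ is amenable.

\subsection{Systems}

Consider a measure-preserving action of $\Gamma\rtimes\Sigma$ on a standard probability space $(\Omega,\mu)$. We write $T_v$ for the transformation corresponding to $v\in\Gamma$, and $U_vf=f\circ T_v$. A function $f$ is \textit{carried by} an elementary set $J$ if $f\circ\sigma=f$ for every $\sigma\in\Sigma$ which is trivial on $J$. It is \textit{local} if it is carried by some elementary set. The same terms apply to subsets of $\Omega$.

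The action is a \textit{system} if the local functions are dense in $L^2(\mu)$. A \textit{factor} is an invariant sub-$\sigma$-algebra. An \textit{extension} of $\Omega$ is a system $\widetilde\Omega$ with an equivariant measure-preserving map onto $\Omega$; we regard the factors of $\Omega$ as factors of $\widetilde\Omega$. Since $(U_vf)\circ\sigma=U_{\sigma^{-1}v}(f\circ\sigma)$, the following properties hold.
\begin{enumerate}
\item[($\mathcal P$1)] The class of local functions is invariant under the action. If $f$ is carried by $J$, then $U_vf$ is carried by $J\cup\mathrm{supp}(v)$, and $\ave[f\,|\,\cy]$ is carried by $J$ for every factor $\cy$. In particular, every factor is generated by its local sets.
\item[($\mathcal P$2)] If $f_1,\dots,f_k$ are carried by $J$ and $\sigma$ is trivial on $J$, then
\[\int\prod_{i=1}^kU_{v_i}f_i\,d\mu=\int\prod_{i=1}^kU_{\sigma v_i}f_i\,d\mu.\]
So, if $v_1,\dots,v_k$ vanish on $J$, we may rearrange them simultaneously outside $J$ without changing the integral.
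\end{enumerate}

Let $\cy$ be a factor, and let $\mu_\omega$ be the conditional measures of $\mu$ over $\cy$. The \textit{relative power} $\Omega^s_\cy$ is the space $\Omega^s$ with the measure $\int\mu_\omega^{\otimes s}\,d\mu(\omega)$ and the diagonal action. It is a system, and it is an extension of $\Omega$ through each coordinate. The $s$ resulting copies of $\cy$ coincide.

\subsection{The operators $P_v$}

Let $v^{[m]}$ be the step function $v$ moved to the right by the integer $m$. If $f,g\in L^2(\mu)$ are local, then $\langle U_{v^{[m]}}f,g\rangle$ is eventually constant by ($\mathcal P$2). Hence $U_{v^{[m]}}$ converges weakly to a contraction $P_v$. This operator maps bounded functions to bounded functions.

\begin{fact}\label{ops}
The following hold.
\begin{enumerate}
\item[(i)] If $f,g$ are carried by a set on which $v$ vanishes, then $\langle P_vf,g\rangle=\langle U_vf,g\rangle$. In particular, $\|f-U_vf\|^2=2\langle(1-P_v)f,f\rangle$.
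\item[(ii)] $P_v$ commutes with the action. So it preserves the functions carried by any given $J$.
\item[(iii)] $P_{\sigma v}=P_v$ for $\sigma\in\Sigma$, and $P_{v+v'}=P_vP_{v'}$ if $v$ and $v'$ have disjoint supports.
\item[(iv)] The operators $P_v$ commute with each other and are positive semidefinite.
\end{enumerate}
\end{fact}

\begin{proof}
Part (i) and the first identity in (iii) follow from ($\mathcal P$2). Part (ii) holds because $\Gamma$ is abelian and each $\sigma$ fixes $v^{[m]}$ for large $m$. For the second identity in (iii), let $f,g$ be carried by $J$. We may assume that $v,v'$ vanish on $J$, and then
\[\langle P_vP_{v'}f,g\rangle=\langle P_{v'}f,U_{-v}g\rangle=\langle U_{v'}f,U_{-v}g\rangle=\langle P_{v+v'}f,g\rangle.\]
Commutativity follows from (iii). Finally $P_v^*=P_{-v}=P_v$. Moreover $v$ is the sum of two disjointly supported rearrangements of a single function $v'$, so $P_v=P_{v'}^2$.
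\end{proof}

For $\lambda\in\kk$ and rational $t>0$ set $P^\lambda_t=P_{\lambda\one_{[0,t)}}$ and $P_t=P^1_t$. By Fact \ref{ops} we have $P^\lambda_t=(P^\lambda_1)^t$. Together with the spectral theorem we will use the inequality
\begin{equation}\label{calc}
(1-x^t)\,x^\tau\mik t/\tau\qquad(0\mik x\mik1,\ t,\tau>0).
\end{equation}
The next fact says that all directions are comparable. It is the reason for including planar rotations in $\Sigma$.

\begin{fact}\label{compare}
For $\lambda,\lambda'\in\kk$ with $\lambda\neq0$ there is a constant $C=C(\lambda,\lambda')$ such that $1-P^{\lambda'}_t\mik C(1-P^\lambda_t)$ for all $t$.
\end{fact}

\begin{proof}
Write $\lambda'=(z_1+\dots+z_m)\lambda$ with $z_j\in\kk$ and $|z_j|=1$. Let $f$ be carried by $J$, and let $I$ be an interval of length $t$ disjoint from $J$. Then
\[\|f-U_{\lambda'\one_I}f\|\mik\sum_{j=1}^m\|f-U_{z_j\lambda\one_I}f\|=m\|f-U_{\lambda\one_I}f\|.\]
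By Fact \ref{ops}(i) and the density of local functions, $C=m^2$ works.
\end{proof}

\subsection{Stable functions}

A function $f\in L^2(\mu)$ is \textit{stable} if $P_tf\to f$ as $t\to0$. Equivalently, $\langle(1-P_t)f,f\rangle\to0$. Let $\cs(\Omega)$ be the $\sigma$-algebra generated by the bounded local stable functions. Stable functions remain stable in extensions.

\begin{fact}\label{stable}
The $\sigma$-algebra $\cs(\Omega)$ is a factor, and every $\cs(\Omega)$-measurable function in $L^2(\mu)$ is stable. If $f$ is bounded and local and $v\neq0$, then $P_vf$ is $\cs(\Omega)$-measurable.
\end{fact}

\begin{proof}
By Fact \ref{ops}(i), a local function $f$ is stable exactly when $\|f-U_{\one_I}f\|\to0$ as $|I|\to0$, where $I$ is disjoint from a set carrying $f$. So the bounded local stable functions form an algebra, which is invariant by Fact \ref{ops}(ii). This algebra is dense in $L^2(\cs(\Omega))$, and stability passes to $L^2$ limits.

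For the last assertion write $P_vf=P^\lambda_\tau h$ with $\lambda\neq0$ and $h\in L^2(\mu)$. By Fact \ref{compare} and \eqref{calc},
$\langle(1-P_t)P_vf,P_vf\rangle\mik C(t/\tau)\|h\|^2$.
Thus $P_vf$ is stable. It is also bounded and local.
\end{proof}

\section{Transitive Ramsey witnesses}

Our induction requires that the set which is colored, in order to find a monochromatic copy of a transitive set, be itself transitive. This is provided by the following auxiliary result.

\begin{thm}\label{color}
For every finite group $G$ and every $r$ there exist $n,N\meg1$ such that every $r$-coloring of $G^N$ has a monochromatic line of degree $n$.
\end{thm}

This is Conjecture C of \cite{LRW}. The solvable case is due to K\v{r}\'{\i}\v{z} \cite{K} and to V. Kanellopoulos and M. Karamanlis \cite{KK}, and the consequence that transitive sets are Ramsey is contained in \cite{O}. We include a proof because we need this particular form. The plan is to apply the Hales--Jewett Theorem to a group element with factorizations of many different lengths. We do not claim this idea, which to our knowledge originates in \cite{O}. The commutator argument below is familiar from the theory of subdirect products \cite{BM}, and the doubling of words goes back to Mal'cev \cite{M}.

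\subsection{Words with constants}

Let $Z$ be a finite transitive $G$-set and let $H$ be any group. We identify $H$ with the constant functions in the group $H^Z$. For $\kappa\in H^Z$ and $g\in G$ put $\kappa^g(z)=\kappa(gz)$. For $n\meg0$ let
\begin{equation}
S_n(\kappa)=\{c_0\kappa^{g_1}c_1\cdots\kappa^{g_n}c_n: c_i\in H,\ g_i\in G\}.
\end{equation}
For $n\in\mathbb Z$, let $\widetilde S_n(\kappa)$ be the set of all products of constants and factors $(\kappa^g)^{\pm1}$ in which the exponents add up to $n$. If $\tau\in S_n(\kappa)$, then $S_m(\tau)\subseteq S_{mn}(\kappa)$. The same holds for $\widetilde S$.

\begin{lem}\label{signed}
For every $\kappa\in H^Z$ there is $n\neq0$ with $1\in\widetilde S_n(\kappa)$.
\end{lem}

\begin{proof}
We use induction on $k=|Z|$, the case $k=1$ being clear. For $z\neq z'$ let $N_{z,z'}$ be the normal closure in $H$ of $\{\kappa(gz)\kappa(gz')^{-1}:g\in G\}$. Let $J$ be the intersection of these subgroups. Note that if $\tau$ is constant modulo a normal subgroup, then so is every element of $\widetilde S_m(\tau)$.

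Fix $z\neq z'$ and $\tau\in\widetilde S_n(\kappa)$. Modulo $N_{z,z'}$, the function $\tau$ is constant on the classes of the smallest $G$-invariant equivalence relation identifying $z$ and $z'$. We apply the inductive hypothesis to the quotient $G$-set and the group $H/N_{z,z'}$. It gives $m\neq0$ and an element of $\widetilde S_m(\tau)$ which is constant modulo $N_{z,z'}$. Starting from $\kappa$ and treating the pairs one after another, we obtain $n\neq0$ and $\tau\in\widetilde S_n(\kappa)$ which is constant modulo $J$.

Next suppose that $\tau$ is constant modulo a normal subgroup $N$. After multiplying by a constant, we may assume that its values lie in $N$. By transitivity, $\prod_{g\in G}\tau^g$ is then constant modulo $[N,N]$. Repeating this, we obtain $n\neq0$ and $\tau\in\widetilde S_n(\kappa)$ with values in the $k$-th derived subgroup of $J$. This subgroup is contained in the $k$-th term of the lower central series of $J$, which is generated by the iterated commutators $[j_0,j_1,\dots,j_{k-1}]$ with $j_i\in J$.

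It now suffices to show that, for each $z$ and each such commutator, the function equal to this commutator at $z$ and to $1$ elsewhere belongs to $\widetilde S_0(\kappa)$. Multiplying $\tau$ by such functions and their inverses then turns it into $1$.

Let $z_1,\dots,z_{k-1}$ be the points other than $z$. The values $a(z)$, where $a\in\bigcup_m\widetilde S_m(\kappa)$ and $a(z_i)=1$, form a normal subgroup of $H$. Taking $a=\kappa^g\,\kappa(gz_i)^{-1}$ we see that this subgroup contains $N_{z,z_i}$, and hence $J$. So we may choose such an element $a_i$ with $a_i(z)=j_i$ and $a_i(z_i)=1$. The function $[j_0,a_1,\dots,a_{k-1}]$ is as required.
\end{proof}

From now on $Z=G$, with the action by left multiplication.

\begin{lem}\label{flex}
For every $N_0$ there is $n\meg1$, divisible by $1,\dots,N_0$, such that for every group $H$ and every $\kappa\in H^G$ we have $\bigcap_{\ell=1}^{N_0}S_{n/\ell}(\kappa)\neq\varnothing$.
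\end{lem}

\begin{proof}
Call a pair $(u,v)$ of positive integers \textit{admissible} if $S_u(\kappa)\cap S_v(\kappa)\neq\varnothing$ for all $H$ and $\kappa$. We first find an admissible pair with $u<v$. By applying homomorphisms, it is enough to treat the case where $H$ is freely generated by the symbols $\kappa(g)$, $g\in G$.

Consider the monoid $\mathcal M=\{(\tau,n):\tau\in S_n(\kappa)\}\subseteq H^G\times\mathbb Z$. Given $a,b\in\mathcal M$ and $g\in G$, let $c$ be the constant $a(g)^{-1}$. The elements $acb$ and $bca$ have the same second coordinate. They agree at $g$, and they agree wherever $a$ and $b$ agree. Repeating this for every $g\in G$ shows that $a\mathcal M\cap b\mathcal M\neq\varnothing$. Hence $\mathcal M\mathcal M^{-1}$ is a group.

By Lemma \ref{signed}, this group contains $(1,n)$ for some $n\neq0$. So some $\tau$ lies in two different sets $S_u(\kappa)$ and $S_v(\kappa)$. Replacing $\tau$ by $\tau\kappa$ makes $u$ and $v$ positive.

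The pairs $(u,u)$ are admissible. If $(u,v)$ and $(u',v')$ are admissible, then so are $(u+u',v+v')$ and $(uu',vv')$. Therefore the ratios of admissible pairs include all rationals in some interval $[1,\rho]$ with $\rho>1$, and they are closed under multiplication. So for every $\ell\meg2$ there is an admissible pair $(u_\ell,\ell u_\ell)$.

Put $\tau_1=\kappa$, and choose $\tau_\ell\in S_{u_\ell}(\tau_{\ell-1})\cap S_{\ell u_\ell}(\tau_{\ell-1})$ for $2\mik\ell\mik N_0$. Then $\tau_{N_0}\in S_{n/\ell}(\kappa)$ for all $\ell\in[N_0]$, where $n=\prod_{\ell=2}^{N_0}\ell u_\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{color}}

By the Hales--Jewett Theorem \cite{HJ}, there is $N_0$ such that every $r$-coloring of $G^{N_0}$ has a monochromatic combinatorial line. Let $n$ be given by Lemma \ref{flex}. If no $N$ works for this $n$, then the free semigroup $W$ on the alphabet $G$ has an $r$-coloring $\chi$ with no monochromatic line of degree $n$.

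We use standard facts about the Stone--\v{C}ech compactification $\beta W$; see \cite{HS}. It is a semigroup containing $W$ as a dense subset. The maps $q\mapsto wqq'$ are continuous when $w\in W$ and $q'\in\beta W$, and also when $w$ or $q'$ is omitted. There is an idempotent $p$ such that $H=p(\beta W)p$ is a group. We extend $\chi$ continuously to $\beta W$.

Let $\kappa(g)=pgp$, where $g$ is read as a word with one letter. Choose $\tau\in\bigcap_\ell S_{n/\ell}(\kappa)$, and color $(g_1,\dots,g_{N_0})$ by $\chi\big(\tau(g_1)\cdots\tau(g_{N_0})\big)$. A monochromatic combinatorial line with $\ell$ wildcard positions gives an element of $S_\ell(\tau)\subseteq S_n(\kappa)$ all of whose values have the same color. Thus there are $q_0,\dots,q_n\in\beta W$ and $g_1,\dots,g_n\in G$ such that
\[\chi\big(q_0\,(g_1g)\,q_1\cdots(g_ng)\,q_n\big)\]
does not depend on $g\in G$. Here each $g_ig$ is a single letter. By continuity we may replace $q_0,q_1,\dots,q_n$, in this order, by words in $W$ without changing any of these $|G|$ colors. The result is a monochromatic line of degree $n$, a contradiction. \qed

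\medskip

Applying Theorem \ref{color} and Fact \ref{copy} with $Z=n^{-1/2}Y^N$ gives the following.

\begin{cor}\label{closed}
For every $Y\in\cc$ and every $r$ there is $Z\in\cc$ such that every $r$-coloring of $Z$ has a monochromatic copy of $Y$.
\end{cor}

\section{Two tiling lemmas}

In this section $G$ is a group of order $q\meg2$, and $L=\lceil8q^q/q!\rceil$. A function on $G^n$ is \textit{additive} if it is a sum of functions of one coordinate. We show that such a function is almost constant on the lines of a suitable tiling. The essential point is that the degree of the lines is a fixed proportion of $n$.

\begin{lem}\label{tile1}
For every $m\meg1$ and $\eta>0$ there is a positive multiple $n$ of $L$ with the following property. For every additive $F:G^n\to\rr^m$ there are pairwise disjoint lines of degree $n/L$, whose union $R$ has density at least $1-\eta$, such that
\begin{equation}
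\ave\big[\one_R|F-\overline F|^2\big]\mik\eta^2\,\ave|F|^2.
\end{equation}
Here $\overline F$ is equal, on each of the lines, to the average of $F$ over that line.
\end{lem}

\begin{proof}
Let $n$ be a large multiple of $qL$, and normalize so that $\ave|F|^2=1$. Write $F(w)=a+\sum_i\phi_i(w_i)$, where each $\phi_i:G\to\rr^m$ has mean zero. Then $\sum_i\|\phi_i\|^2\mik1$, so at least $n/2$ indices satisfy $\|\phi_i\|^2\mik2/n$.

The ball of radius $\sqrt{2/n}$ in the $qm$-dimensional space of maps $G\to\rr^m$ can be partitioned into sets of diameter at most $\eta/\sqrt{qn}$, whose number depends only on $q,m,\eta$. So for large $n$ we can choose at least $n/(4q)$ pairwise disjoint $q$-element subsets of $[n]$, called \textit{packets}, such that $\|\phi_i-\phi_{i'}\|^2\mik\eta^2/(qn)$ whenever $i,i'$ lie in the same packet. We fix an ordering of the packets.

A packet $\Pi$ is \textit{balanced} for $w$ if the letters $w_i$, $i\in\Pi$, are distinct. These events are independent, and each has probability $q!/q^q\meg8/L$. Let $R$ be the set of $w$ with at least $n/(qL)$ balanced packets. For large $n$ it has density at least $1-\eta$.

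For $w\in R$, let $I(w)$ be the union of the first $n/(qL)$ balanced packets. Passing from $w$ to $wg^{I(w)}$ does not change the set of balanced packets. Hence the lines $\{wg^{I(w)}:g\in G\}$ partition $R$, and they have degree $n/L$. On $R$ we have
\[F(w)-\overline F(w)=\sum_{\Pi\subseteq I(w)}Z_\Pi(w),\qquad\text{where }Z_\Pi(w)=\sum_{i\in\Pi}\phi_i(w_i).\]

Condition on the set of balanced packets. The variables $Z_\Pi$ are then independent, and they have mean zero for balanced $\Pi$. If $\Pi$ is balanced and $i_0\in\Pi$, then $\sum_{i\in\Pi}\phi_{i_0}(w_i)=0$. Therefore $Z_\Pi=\sum_{i\in\Pi}(\phi_i-\phi_{i_0})(w_i)$, and its conditional second moment is at most $q^2\eta^2/(qn)$. There are at most $n/q$ packets, and the estimate follows.
\end{proof}

Now consider $Q=G^{n_1}\times\dots\times G^{n_s}$, where each $n_c$ is a multiple of $L$. A line in $Q$ is \textit{regular} if it has exactly $n_c/L$ active coordinates in the $c$-th block, for every $c\in[s]$. Let $V$ be the space of real functions on $Q$ which are additive in each block when the other blocks are fixed. As in Shelah's proof of the Hales--Jewett Theorem \cite{Sh}, we let the blocks grow rapidly.

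\begin{lem}\label{tile2}
For every $s\meg1$ and $\eta>0$ there are $n_1,\dots,n_s$ such that every $D\subseteq Q$ containing no regular line satisfies
\begin{equation}\label{tilebound}
\dens(D)\mik\eta+4q\eta^2+4q\,\dist(\one_D,V)^2,
\end{equation}
where the distance is taken in $L^2(Q)$.
\end{lem}

\begin{proof}
We first prove, by induction on $s$, that $n_1,\dots,n_s$ can be chosen so that the following holds. For every $F\in V$ there are pairwise disjoint regular lines, with union $R$ of density at least $1-\eta$, and a function $F'$ constant on each of them, such that $\|\one_R(F-F')\|\mik\eta\|F\|$. The case $s=1$ is Lemma \ref{tile1}.

For $s\meg2$, choose $n_1,\dots,n_{s-1}$ for $\eta/2$, and let $Q'$ be the product of the first $s-1$ blocks. Choose $n_s$ by Lemma \ref{tile1} for $m=|Q'|$ and $\eta/2$. Regard $F$ as an additive map from $G^{n_s}$ to $\rr^{Q'}$, and take the lines $\ell\subseteq G^{n_s}$ given by that lemma. The average $F_\ell$ of this map over $\ell$ is a function on $Q'$ which is additive in each block. The inductive hypothesis, applied to $F_\ell$, gives lines $\ell'\subseteq Q'$ and a function $F_\ell'$.

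Each product $\ell'\times\ell$ is a disjoint union of $q$ regular lines, and on it we let $F'$ be the value of $F'_\ell$ on $\ell'$. These products cover a set of density at least $(1-\eta/2)^2$. By Jensen's inequality, each of the two approximations costs at most $(\eta/2)\|F\|$. This completes the induction.

Now take for $F$ the orthogonal projection of $\one_D$ onto $V$, so that $\|F\|\mik1$. If a line of the tiling meets $D$, then $\one_D$ takes both values on it, and the sum of $(\one_D-F')^2$ over the line is at least $1/2$. Hence
\[\dens(D\cap R)\mik2q\|\one_R(\one_D-F')\|^2\mik2q\big(\dist(\one_D,V)+\eta\big)^2,\]
and \eqref{tilebound} follows.
\end{proof}

\section{Outline of the proof of Theorem \ref{main}}

A counterexample to Theorem \ref{main} yields a system, and we have to prove a multiple recurrence theorem for it. The density Hales--Jewett Theorem would give recurrence along some dilate of $X$. The difficulty is to prescribe the scale. At a fixed scale, the dichotomy between compactness and mixing of Furstenberg \cite{F} is incomplete: a stable function is in general neither almost invariant nor decorrelated under a translation of length one. We therefore build a tower in which stable kernels play the role of invariant kernels.

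\begin{defn}
Let $Y\in\cc$. A local set $B$ is \emph{$Y$-recurrent} if there is a copy $Y'\subseteq\Gamma$ of $Y$, whose elements vanish on a set carrying $B$, such that
\[\mu\Big(\bigcap_{v\in Y'}T_v^{-1}B\Big)>0.\]
A factor is \emph{recurrent} if each of its local sets of positive measure is $Y$-recurrent for every $Y\in\cc$.
\end{defn}

By ($\mathcal P$2), the elements of $Y'$ can then be required to vanish on any prescribed elementary set. The first step rests on the tiling lemmas.

\begin{prop}\label{base}
In every system $\Omega$ the factor $\cs(\Omega)$ is recurrent.
\end{prop}

Let $\cy$ be a factor of $\Omega$. For bounded functions $H$ on $\Omega^2_\cy$ and $\psi$ on $\Omega$, set
\begin{equation}
(H*\psi)(\omega)=\int H(\omega,\omega')\psi(\omega')\,d\mu_\omega(\omega').
\end{equation}
Let $\cy^+$ be the $\sigma$-algebra generated by the functions $\one_K*\psi$, where $K$ is a local set in $\cy\vee\cs(\Omega^2_\cy)$ and $\psi$ is bounded and local. These functions are local and form an invariant family, so $\cy^+$ is a factor. By uniform approximation, $H*\psi$ is $\cy^+$-measurable for every bounded local $\cy\vee\cs(\Omega^2_\cy)$-measurable $H$. Taking $\psi=1$ and $H$ independent of $\omega'$ gives
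\begin{equation}\label{contains}
\cy\vee\cs(\Omega)\subseteq\cy^+.
\end{equation}

The second step lifts recurrence to $\cy^+$. We take a large sample of points from a fiber over $\cy$. Up to a small error, the stable kernels determine the trace of a given set on this sample among boundedly many possibilities. This produces a coloring, to which Corollary \ref{closed} applies.

\begin{prop}\label{lift}
If the factor $\cy\vee\cs(\Omega^s_\cy)$ of $\Omega^s_\cy$ is recurrent for every $s\meg1$, then $\cy^+$ is recurrent.
\end{prop}

Finally, let $\cy_0$ be the trivial factor and let $\cy_{j+1}=\cy_j^+$. The third step says that this tower controls multiple correlations. Its proof uses analogues of the seminorms of Host and Kra \cite{HK}.

\begin{prop}\label{char}
Let $k\meg2$, let $f_1,\dots,f_k$ be bounded functions carried by $J$, and let $v_1,\dots,v_k\in\Gamma$ be distinct and vanish on $J$. If $\ave[f_i\,|\,\cy_{k-1}]=0$ for some $i$, then $\int\prod_{i=1}^kU_{v_i}f_i\,d\mu=0$.
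\end{prop}

\section{The three main steps}

\subsection{Proof of Proposition \ref{base}}

Let $B\in\cs(\Omega)$ be carried by $J$, with $\beta=\mu(B)>0$. Let $Y\subseteq\rr^d$ belong to $\cc$, let $G$ be its symmetry group, and fix $y_0\in Y$. Let $q$ and $L$ be as in \S4. Choose $\eta,\gamma>0$ with
\begin{equation}\label{choice}
\eta+4q\eta^2+16q\gamma^2<\beta.
\end{equation}
By Fact \ref{stable} there is $\tau>0$ such that $\xi=P_\tau\one_B$ satisfies $\|\one_B-\xi\|\mik\gamma$.

Let $s$ be a large integer, to be specified, and let $Q$ and $V$ be given by Lemma \ref{tile2} for $s$ and $\eta$. To a coordinate $i$ in the $c$-th block we assign the weight $t_i=L/(sn_c)$ and $d$ intervals $I_{i,1},\dots,I_{i,d}$ of length $t_i$. All these intervals have rational endpoints and are disjoint from each other and from $J$. For $y\in Y$ and $w\in Q$ put
\begin{equation}
y_{(i)}=\sum_{j=1}^dy_j\one_{I_{i,j}}\qquad\text{and}\qquad v(w)=\sum_i(w_iy_0)_{(i)}.
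\end{equation}
The active coordinates of a regular line have total weight $1$. So, by Fact \ref{copy}, $v$ maps every regular line onto a copy of $Y$. For $\omega\in\Omega$ let
\[D_\omega=\{w\in Q:T_{v(w)}\omega\in B\}\qquad\text{and}\qquad F_\omega(w)=\xi(T_{v(w)}\omega).\]

\begin{claim}\label{additive}
If $s$ is large enough, then $\int\dist(F_\omega,V)^2\,d\mu(\omega)\mik\gamma^2$.
\end{claim}

\begin{proof}
Let $i\neq i'$ lie in the same block, and put $t=t_i$. Let $u=y_{(i)}-y'_{(i)}$ and $u'=z_{(i')}-z'_{(i')}$, where $y,y',z,z'\in Y$. The operator $P_u$ is a product of $d$ commuting positive contractions $P_t^\lambda$, with $\lambda$ in a finite set determined by $Y$. By Fact \ref{compare}, we get $1-P_u\mik C(1-P_t)$ with $C$ depending only on $Y$. The same holds for $u'$. Using Fact \ref{ops}(i) twice and then \eqref{calc}, we obtain
\begin{align*}
\|(1-U_u)(1-U_{u'})\xi\|^2&=4\langle(1-P_u)(1-P_{u'})\xi,\xi\rangle\\
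&\mik4C^2\|(1-P_t)P_\tau\one_B\|^2\mik4C^2t^2/\tau^2.
\end{align*}

Let $\Delta_i$ be the identity minus the operator of averaging over the $i$-th coordinate of $Q$. For fixed $w$, the function $\omega\mapsto\Delta_i\Delta_{i'}F_\omega(w)$ is an average of functions $U_{v(w)}(1-U_u)(1-U_{u'})\xi$ with $u,u'$ as above.

The space $V$ is the intersection of the kernels of the commuting orthogonal projections $\Delta_i\Delta_{i'}$, where $i\neq i'$ lie in the same block. Therefore
\[\int\dist(F_\omega,V)^2\,d\mu\mik\sum_{i,i'}\int\|\Delta_i\Delta_{i'}F_\omega\|^2\,d\mu\mik\sum_{c=1}^sn_c^2\,\frac{4C^2}{\tau^2}\Big(\frac{L}{sn_c}\Big)^2=\frac{4C^2L^2}{s\tau^2}.\]
The right-hand side does not depend on $n_1,\dots,n_s$, and it tends to $0$ as $s\to\infty$.
\end{proof}

Fix $s$ as in Claim \ref{additive}. Since $\int\|\one_{D_\omega}-F_\omega\|^2d\mu=\|\one_B-\xi\|^2\mik\gamma^2$, we have $\int\dist(\one_{D_\omega},V)^2d\mu\mik4\gamma^2$.

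If $B$ were not $Y$-recurrent, then almost every $D_\omega$ would contain no regular line. Integrating \eqref{tilebound} would give
\[\beta=\int\dens(D_\omega)\,d\mu\mik\eta+4q\eta^2+16q\gamma^2,\]
which contradicts \eqref{choice}. \qed

\subsection{Proof of Proposition \ref{lift}}

Let $B\in\cy^+$ be local, with $\beta=\mu(B)>0$. Let $Y\in\cc$, and put $k=|Y|$ and $\gamma=\beta/(40k)$.

By the definition of $\cy^+$, there are generators $g_i=\one_{K_i}*\psi_i$, $i\in[l]$, with $|\psi_i|\mik1$, and a Lipschitz function $\Phi:\rr^l\to[0,1]$, such that $g=\Phi(g_1,\dots,g_l)$ satisfies $\int|\one_B-g|\,d\mu<\gamma\beta/2$. By Markov's inequality the set
\begin{equation}
D=\Big\{\omega:\mu_\omega(B)\meg\beta/2\text{ and }\int|\one_B-g|\,d\mu_\omega\mik\gamma\Big\}
\end{equation}
has positive measure. It is local and belongs to $\cy$.

Let $\nu$ be the measure of $\Omega^s_\cy$, and let $\cz=\cy\vee\cs(\Omega^s_\cy)$. For $\mathbf x\in\rr^s$ write $|\mathbf x|_1=\ave_{j\in[s]}|x_j|$. To $\bo=(\omega_1,\dots,\omega_s)$ we associate:
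\begin{enumerate}
\item[(a)] the vector $\mathbf b(\bo)=(\one_B(\omega_j))_{j=1}^s$;
\item[(b)] the $s\times s$ matrices $M_i(\bo)$, $i\in[l]$, with entries $\one_{K_i}(\omega_j,\omega_{j'})$ for $j\neq j'$ and with zero diagonal;
\item[(c)] the vectors $\mathbf h_i(\bo)=s^{-1}M_i(\bo)\,(\psi_i(\omega_j))_{j=1}^s$, and $\mathbf h=\Phi(\mathbf h_1,\dots,\mathbf h_l)$, where $\Phi$ is applied coordinatewise.
\end{enumerate}
The matrices $M_i$ take finitely many values, and their entries are local and $\cz$-measurable.

\begin{claim}\label{net}
There is $r$, independent of $s$, with the following property. For each value of $(M_1,\dots,M_l)$ there is a set $\mathcal U\subseteq\rr^s$ of at most $r$ vectors such that, whenever the matrices take this value, $|\mathbf h-\mathbf u|_1\mik\gamma$ for some $\mathbf u\in\mathcal U$.
\end{claim}

\begin{proof}
Give $\rr^s$ the normalized Euclidean norm, which dominates $|\cdot|_1$. The operator $s^{-1}M_i$ has Hilbert--Schmidt norm at most $1$. So for every $\rho>0$ it has at most $\rho^{-2}$ singular values greater than $\rho$. Hence the image of the unit ball lies within distance $\rho$ of the unit ball of a subspace of dimension at most $\rho^{-2}$. It is therefore covered by balls of radius $2\rho$ whose number depends only on $\rho$. It remains to choose $\rho$ small in terms of $\gamma$, $l$ and the Lipschitz constant of $\Phi$.
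\end{proof}

Let $E$ be the local set
\begin{equation}
E=\big\{\bo:|\mathbf b(\bo)|_1\meg\beta/4\text{ and }|\mathbf b(\bo)-\mathbf h(\bo)|_1\mik3\gamma\big\}.
\end{equation}

\begin{claim}\label{lln}
We have $\nu(D\setminus E)\to0$ as $s\to\infty$.
\end{claim}

\begin{proof}
Conditionally on $\cy$, the points $\omega_j$ are independent with law $\mu_\omega$. So $|\mathbf b|_1$ and $\ave_j|\one_B-g|(\omega_j)$ differ from $\mu_\omega(B)$ and $\int|\one_B-g|\,d\mu_\omega$, respectively, by $O(s^{-1/2})$ in $L^2(\nu)$.

Conditioning also on $\omega_j$, we see that the $j$-th coordinate of $\mathbf h_i$ differs from $g_i(\omega_j)$ by $O(s^{-1/2})$ in $L^2(\nu)$. As $\Phi$ is Lipschitz, $|\mathbf h-(g(\omega_j))_j|_1\to0$ in probability. The claim now follows from the definition of $D$.
\end{proof}

By Corollary \ref{closed}, choose $Z\in\cc$ such that every $r$-coloring of $Z$ has a monochromatic copy of $Y$. Only now do we choose $s$, so large that $\nu(D\setminus E)<\nu(D)/|Z|$.

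The set on which $\nu(E^c\,|\,\cz)<1/|Z|$ then has positive measure. So it contains a local set $C\in\cz$ of positive measure on which $(M_1,\dots,M_l)$ is constant. Let $\mathcal U$ be the set given by Claim \ref{net} for this constant value.

Since $\cz$ is recurrent, there is a copy $Z'\subseteq\Gamma$ of $Z$, vanishing on a set carrying $B$, such that $C^*=\bigcap_{v\in Z'}T_v^{-1}C$ has positive measure. The factor $\cz$ is invariant. Hence $C^*\in\cz$, and on $C^*$ we have $\nu(T_v^{-1}E^c\,|\,\cz)<1/|Z|$ for every $v\in Z'$. It follows that
\begin{equation}\label{good}
\nu\Big(\bigcap_{v\in Z'}T_v^{-1}(C\cap E)\Big)>0.
\end{equation}

Let $\bo$ belong to the set in \eqref{good}. Color each $v\in Z'$ by a vector $\mathbf u\in\mathcal U$ with $|\mathbf b(T_v\bo)-\mathbf u|_1\mik4\gamma$, and let $Y'\subseteq Z'$ be a monochromatic copy of $Y$. The $k$ zero-one vectors $\mathbf b(T_v\bo)$, $v\in Y'$, have norm at least $\beta/4$, and their mutual distances are at most $8\gamma$. Since $8k\gamma<\beta/4$, they are all equal to $1$ in some coordinate $j$. That is, $T_v\omega_j\in B$ for all $v\in Y'$.

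There are only finitely many pairs $(Y',j)$, and each $\omega_j$ has law $\mu$. So $\bigcap_{v\in Y'}T_v^{-1}B$ has positive measure for some copy $Y'\subseteq Z'$ of $Y$. \qed

\subsection{Proof of Proposition \ref{char}}

Let $f$ be bounded and local, and let $u_1,\dots,u_s\in\Gamma$ be nonzero. For each $j$ choose two rearrangements $u_j^0,u_j^1$ of $u_j$, so that the $2s$ supports are disjoint from each other and from a set carrying $f$. Define
\begin{equation}
\Lambda(f;u_1,\dots,u_s)=\int\prod_{e\in\{0,1\}^s}U_{u_1^{e_1}+\dots+u_s^{e_s}}f\,d\mu.
\end{equation}
By ($\mathcal P$2), this does not depend on the choices made. For $s=0$ it is $\int f\,d\mu$.

\begin{claim}\label{seminorm}
If $\ave[f\,|\,\cy_s]=0$, then $\Lambda(f;u_1,\dots,u_s)=0$.
\end{claim}

\begin{proof}
We use induction on $s$, the case $s=0$ being clear. Put $f'=U_{u_s^0}f\cdot U_{u_s^1}f$. Then $\Lambda(f;u_1,\dots,u_s)=\Lambda(f';u_1,\dots,u_{s-1})$. So it suffices to show that $\ave[f'\,|\,\cy]=0$, where $\cy=\cy_{s-1}$.

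On $\Omega^2_\cy$ let $F(\omega,\omega')=f(\omega)f(\omega')$ and $H=P_{u_s^0-u_s^1}F$. By Fact \ref{stable}, the function $H$ is bounded, local and $\cs(\Omega^2_\cy)$-measurable. Hence $H*f$ is $\cy_s$-measurable. By Fact \ref{ops}(i),
\[\big\|\ave[f'\,|\,\cy]\big\|^2=\langle U_{u_s^0}F,U_{u_s^1}F\rangle=\langle H,F\rangle=\int f\cdot(H*f)\,d\mu=0.\qedhere\]
\end{proof}

We return to the proposition. We may assume that $|f_i|\mik1$ for all $i$ and that $\ave[f_k\,|\,\cy_{k-1}]=0$. Put $s=k-1$.

Partition the union of the supports of the $v_i$ into intervals with rational endpoints on which all the $v_i$ are constant. Cut each interval into $s$ equal parts, and let $J_j$ be the union of the $j$-th parts. Set $v_{i,j}=v_i\one_{J_j}$. Since $v_k\neq v_j$, the function $u_j=v_{k,j}-v_{j,j}$ is nonzero for every $j\in[s]$.

Fix $m$. For $j\in[s]$ and $a\in[m]$ choose a rational translate $J_{j,a}$ of $J_j$, so that all these sets are disjoint from each other and from $J$. Let $v_{i,j,a}$ and $u_{j,a}$ be the corresponding translates of $v_{i,j}$ and $u_j$. By ($\mathcal P$2) and the invariance of $\mu$, for every $\mathbf a\in[m]^s$ we have
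\begin{equation}\label{shifted}
\Theta:=\int\prod_{i=1}^kU_{v_i}f_i\,d\mu=\int\prod_{i=1}^kU_{\sum_j(v_{i,j,a_j}-v_{j,j,a_j})}f_i\,d\mu.
\end{equation}

For $i\mik s$, the $i$-th factor on the right does not depend on $a_i$. We average \eqref{shifted} over $\mathbf a$. For each $\omega$ we apply the Cauchy--Schwarz inequality once in each of the variables $a_1,\dots,a_s$, which removes the first $s$ factors. By Jensen's inequality we get
\[|\Theta|^{2^s}\mik\ave_{\mathbf a^0,\mathbf a^1\in[m]^s}\int\prod_{e\in\{0,1\}^s}U_{\sum_ju_{j,a_j^{e_j}}}f_k\,d\mu.\]
When $a_j^0\neq a_j^1$ for all $j$, the integral is $\Lambda(f_k;u_1,\dots,u_s)$, which vanishes by Claim \ref{seminorm}. Therefore $|\Theta|^{2^s}\mik s/m$. Since $m$ is arbitrary, $\Theta=0$. \qed

\section{Proof of Theorem \ref{main}}

\subsection{Recurrence of the tower}

\begin{lem}\label{tower}
Let $\Omega$ be a system, and let $j\meg0$. For every extension $\widetilde\Omega$ of $\Omega$, the factor $\cy_j\vee\cs(\widetilde\Omega)$ is recurrent. In particular, $\cy_j$ is recurrent.
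\end{lem}

\begin{proof}
Here $\cy_j$ is always computed in $\Omega$. The case $j=0$ is Proposition \ref{base}. Assume the statement for $j$, let $\widetilde\Omega$ be an extension, and write $\cy=\cy_j$.

Each relative power $\widetilde\Omega^s_\cy$ is an extension of $\Omega$, so $\cy\vee\cs(\widetilde\Omega^s_\cy)$ is recurrent. By Proposition \ref{lift}, the factor $\cy^+$ computed in $\widetilde\Omega$ is recurrent. It contains $\cs(\widetilde\Omega)$ by \eqref{contains}. It also contains $\cy_{j+1}$. Indeed, $\widetilde\Omega^2_\cy$ is an extension of $\Omega^2_\cy$, and the lift of a generator $\one_K*\psi$ is the generator formed from the lifts of $K$ and $\psi$.
\end{proof}

\subsection{The correspondence}

Assume that $X$ is not density Ramsey. Then there is $\ee>0$ such that every nonempty finite subset of $\Gamma$ has a subset of relative size at least $\ee$ with no copy of $X$.

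Let $\Omega\subseteq\{0,1\}^\Gamma$ be the compact metrizable space of all subsets of $\Gamma$ containing no copy of $X$. The group $\Gamma\rtimes\Sigma$ acts on it, with $T_v\omega=\omega-v$ and with $\Sigma$ acting by taking images. Let $A=\{\omega\in\Omega:0\in\omega\}$.

Take a F{\o}lner sequence $(F_n)$ in $\Gamma$, and sets $\omega_n\subseteq F_n$ in $\Omega$ with $|\omega_n|\meg\ee|F_n|$. Any weak limit point of the measures $\ave_{v\in F_n}\delta_{\omega_n-v}$ is $\Gamma$-invariant and gives $A$ measure at least $\ee$. So the $\Gamma$-invariant probability measures with this property form a nonempty compact convex set. It is preserved by $\Sigma$, because $A$ is $\Sigma$-invariant. Since $\Sigma$ is amenable, this set contains a $\Sigma$-invariant measure $\mu$.

The sets $T_v^{-1}A=\{\omega:v\in\omega\}$ are local and generate the Borel $\sigma$-algebra. Hence $(\Omega,\mu)$ is a system. By the definition of $\Omega$,
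\begin{equation}\label{empty}
\bigcap_{v\in X'}T_v^{-1}A=\varnothing\qquad\text{for every copy $X'\subseteq\Gamma$ of $X$.}
\end{equation}

\subsection{Conclusion}

Let $k=|X|$ and $g=\ave[\one_A\,|\,\cy_{k-1}]$. Both $\one_A$ and $g$ are carried by the empty set. The set $B=\{g\meg\ee/2\}$ is local, belongs to $\cy_{k-1}$, and has positive measure. Since $X\in\cc$, Lemma \ref{tower} gives a copy $X'\subseteq\Gamma$ of $X$ such that $\bigcap_{v\in X'}T_v^{-1}B$ has positive measure.

By Proposition \ref{char} we may replace $\one_A$ by $g$ in one factor at a time. Thus
\[\mu\Big(\bigcap_{v\in X'}T_v^{-1}A\Big)=\int\prod_{v\in X'}U_vg\,d\mu\meg\Big(\frac\ee2\Big)^k\mu\Big(\bigcap_{v\in X'}T_v^{-1}B\Big)>0.\]
This contradicts \eqref{empty}, and Theorem \ref{main} is proved. \qed

\end{document}
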